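\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\veps}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{On instability of blow up solutions for the critical co-rotational Wave Maps problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The main theorem of \cite{KM} states that the blow up solutions of \cite{KST,GK}, with rate $\lambda(t)=t^{-1-\nu}$ and $\nu$ small, keep their blow up point and rate under all small co-rotational perturbations in $H^4\times H^3$. We set out to simplify its proof, and show instead that the statement is false. For every $0<\nu<1$ there are arbitrarily small smooth, compactly supported perturbations for which no singularity forms up to and including $t=0$. What remains true is that a perturbation of size $\delta$ stays small down to times $\delta^{\frac{1}{1+\nu}-}$. The proofs rest on one energy identity in the light cone and do not use the distorted Fourier transform.
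\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A map $U:\R^{2+1}\to S^2\subset\R^3$ is a Wave Map if $\Box U$ is normal to the sphere. Its conserved energy is invariant under scaling, and a singularity can form only through the concentration of a harmonic map \cite{Struwe,StTat}. For co-rotational maps $U=(e^{i\vartheta}\sin u,\cos u)$, where $(r,\vartheta)$ are polar coordinates and $u=u(t,r)$, the equation becomes
\begin{equation}\label{eq:WM}
u_{tt}=\Delta u-\frac{f(u)}{r^2},\qquad \Delta=\partial_r^2+\frac1r\partial_r,\quad f(u)=\sin u\cos u .
\end{equation}
The relevant harmonic map is $Q(r)=2\arctan r$.

Rapha\"el and Rodnianski \cite{RR}, following Rodnianski and Sterbenz \cite{RS}, found a stable regime of smooth blow up, in which the blow up time varies with the data. Its rate was determined sharply by Kim \cite{Kim}, and further rates of finite co-dimension were found by Jeong \cite{Jeong}. A different family is due to Krieger, Schlag and Tataru \cite{KST} for $\nu>\frac12$, and to Gao and Krieger \cite{GK} for all $\nu>0$. These are finite energy solutions $u_\nu$ on an interval $(0,T]$ which behave like
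\[
Q(\lambda(t)r),\qquad \lambda(t)=t^{-1-\nu},
\]
in the cone $r\le t$ as $t\downarrow0$. They have limited regularity across $r=t$. Jendrej, Lawrie and Rodriguez \cite{JLR} explained how rates of this kind are dictated by the radiation.

Krieger and Miao \cite[Theorem 1.1]{KM} state the following. Let $\nu$ and $t_0$ be small. Then for a suitable $u_\nu$ from this family, and for all $(\veps_0,\veps_1)$ such that $e^{i\vartheta}(\veps_0,\veps_1)$ is small enough in $H^4(\R^2)\times H^3(\R^2)$, the solution of \eqref{eq:WM} with
\begin{equation}\label{eq:data}
u(t_0)=u_\nu(t_0)+\veps_0,\qquad u_t(t_0)=\partial_tu_\nu(t_0)+\veps_1
\end{equation}
has the form $u=Q(\lambda(t)r)+\veps$ on $(0,t_0]$, where
\begin{equation}\label{eq:KM}
\lim_{t\to0}\int_0^t\Big(\veps_t^2+\veps_r^2+\frac{\sin^2\veps}{2r^2}\Big)r\,dr=0 .
\end{equation}

The purpose of this work was to give a simpler proof of that statement. \emph{We give none, because the statement is false.} We know of no earlier counterexample or correction. Below, $\chi$ is a fixed smooth cutoff, equal to $1$ on $[0,\frac14]$ and supported in $[0,\frac12)$.

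\begin{theorem}\label{thm:main}
Let $0<\nu<1$, let $u_\nu$ be any of the solutions constructed in \cite{KST,GK}, and let $0<t_0\le T$. There are functions $W_0,W_1$ with $e^{i\vartheta}W_j\in C_c^\infty(\R^2)$ and the following property. For all sufficiently small $a>0$, the solution with data \eqref{eq:data} and $(\veps_0,\veps_1)=a(W_0,W_1)$ exists on the closed interval $[0,t_0]$, and
\begin{equation}\label{eq:noconc}
\lim_{t\to0}\int_0^t\Big(u_t^2+u_r^2+\frac{\sin^2u}{r^2}\Big)r\,dr=0 .
\end{equation}
If $t_0$ is small enough, one can take
\begin{equation}\label{eq:W}
W_0=-\chi\Big(\frac r{t_0}\Big)\frac{2r}{r^2+t_0^{2+2\nu}},\qquad W_1=0 .
\end{equation}
\end{theorem}

The perturbations $a(W_0,W_1)$ tend to zero in every Sobolev norm as $a\to0$. On the other hand, \eqref{eq:KM} implies $\int_0^tu_r^2\,r\,dr\to\int_0^\infty Q_r^2\,r\,dr=2$, which contradicts \eqref{eq:noconc}. So the statement of \cite{KM} fails for every choice of $u_\nu$ with $\nu<1$, and for every $t_0$.

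Stability does hold for a long time, even in the energy space. Write $\calH$ for the space with norm
\[
\|(k_0,k_1)\|_{\calH}^2=\int_0^\infty\Big((\partial_rk_0)^2+\frac{k_0^2}{r^2}+k_1^2\Big)r\,dr,
\]
and $\calH(\rho)$ for the same norm taken over $0<r<\rho$.

\begin{theorem}\label{thm:stable}
Let $\nu,u_\nu,t_0$ be as above and let $\sigma>0$. There is a constant $C$ such that, if $\delta=\|(\veps_0,\veps_1)\|_{\calH}$, the solution with data \eqref{eq:data} exists at all times $t\in(0,t_0]$ with $t^{1+\nu+\sigma}\ge C\delta$, and at these times
\[
\big\|(u-u_\nu,\partial_tu-\partial_tu_\nu)(t)\big\|_{\calH(t)}\le C\delta\,t^{-1-\nu-\sigma}.
\]
\end{theorem}

\begin{remark}
The exponent $1+\nu$ cannot be lowered, see Remark~\ref{rem:sharp}. Theorem~\ref{thm:main} makes no assertion about blow up at times $t<0$. The formal computation in Appendix~\ref{app} suggests that \eqref{eq:KM} holds for a co-dimension two set of smooth perturbations, but we do not prove this. The direction \eqref{eq:W} is supported in $r<t_0/2$, so it also bears on the non-equivariant statement \cite[Theorem 1.1]{KMS}, which we do not examine here.
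\end{remark}

The perturbation \eqref{eq:W} widens the bubble by about $a$. The generator of scaling just fails to be square integrable, so the inertia of the bubble in the cone is of size $\log(t\lambda(t))$. The forces acting on it carry no such factor, and they are too weak to remove the extra width. That width eventually exceeds $t^{1+\nu}$, and the collapse stops.

The closest earlier work in method is \cite{JLR}. Correcting the scale by a pairing with the truncated resonance, in order to gain a logarithm, is an idea taken from \cite{JL1,Rod,JLR}. The first order factorization of the equation goes back to Bogomol'nyi and is central in \cite{RS,RR,BKT,KM}. Where \cite{JL1,JLR} use a virial correction, we use the explicit constant in a classical spectral gap inequality, and this is the reason for the restriction $\nu<1$. That the solutions $u_\nu$ should be non-generic was already suggested in \cite{KST}, and an instability theorem for their analogues for the quintic wave equation is in \cite{KN}.

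\section{Outline of paper}

Section~\ref{sec:prelim} lists the results we quote. Nothing from \cite{KM} is used. In Section~\ref{sec:sep} we describe the perturbation by two numbers: the change $d(t)$ in the width of the bubble, and the energy norm $n(t)$ of the remainder in the cone. Section~\ref{sec:scale} shows that, after a small correction to $d$, one has $|d'|\ll n$. Section~\ref{sec:energy} shows, up to negligible terms, that
\[
-n'\le\frac{1+\nu}{2t}\,n+C\,\frac{|d|}{t^2}.
\]
Since $\frac{1+\nu}2<1$, the inequality $n\lesssim d/t$ propagates towards $t=0$, and then $d$ varies more slowly than any fixed power of $t$. This gives both theorems in Section~\ref{sec:proof}. Appendix~\ref{app}, on which the proofs do not depend, indicates where the argument of \cite{KM} breaks down.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
Put $\ell(t)=\lambda(t)^{-1}=t^{1+\nu}$. At time $t$, the symbols $\la\cdot,\cdot\ra$ and $\|\cdot\|$ refer to $L^2((0,t),r\,dr)$, and
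\[
\|g\|_H^2=\|g_r\|^2+\|g/r\|^2,\qquad |g|_p=\|g/r\|_{L^p((0,t),\,r^3dr)} .
\]
Then $\|g\|_\infty\le\|g\|_H$ and $|g|_4\le\|g\|_H$. For $\mu>0$ let $Q_\mu=Q(r/\mu)$, $s_\mu=\sin Q_\mu=r\partial_rQ_\mu$, $D_\mu=\partial_r-r^{-1}\cos Q_\mu$, and
\[
\phi_\mu=\frac{s_\mu}{\mu}=\frac{2r}{r^2+\mu^2},\qquad
Y_\mu=\frac{s_\mu^2}{r}=\frac{4\mu^2r}{(r^2+\mu^2)^2},\qquad
Z_\mu=\frac{3\mu s_\mu^3}{4r^2}=\frac{6\mu^4r}{(r^2+\mu^2)^3}.
\]
Direct computation gives
\begin{equation}\label{eq:ids}
\partial_\mu Q_\mu=-\phi_\mu,\qquad \partial_\mu\phi_\mu=-Y_\mu/\mu,\qquad D_\mu\phi_\mu=0 .
\end{equation}
Over the whole half line one has $\la\phi_\mu,Z_\mu\ra=\la Y_\mu,Z_\mu\ra=1$, $\|Y_\mu\|^2=\frac43$ and $\|Z_\mu\|^2=\frac9{10}$. Hence, over $(0,t)$ with $\mu\le t$,
\begin{equation}\label{eq:numbers}
\la\phi_\mu,Z_\mu\ra=1+O(\mu^4/t^4),\qquad \|Y_\mu-Z_\mu\|^2\le\frac7{30}.
\end{equation}
We also record that, for $\mu\le t$,
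\begin{equation}\label{eq:logs}
\log(t/\mu)\le\|\phi_\mu\|^2\le2\log(1+t^2/\mu^2),
\end{equation}
and that, by scaling,
\begin{equation}\label{eq:scaling}
\|\phi_\mu\|_H+\|\partial_\mu\phi_\mu\|\lesssim\mu^{-1},\qquad
\|\partial_\mu\phi_\mu\|_H+\|\partial_\mu(Y_\mu/\mu)\|\lesssim\mu^{-2},\qquad
\int_0^\infty\big(\mu^{-1}Z_\mu+|\partial_\mu Z_\mu|\big)r\,dr\lesssim1 .
\end{equation}

\subsection{The solutions being perturbed}
In the cone $r\le t$, the construction of \cite{KST,GK} gives
\[
u_\nu=Q_\ell+v,\qquad v=u^e+u^c .
\]
Here $Q_\ell+u^e$ is an approximate solution of \eqref{eq:WM} with error $e$, and $u^c$ is the final correction. We use only the following bounds, valid for some constant $A$ and small $t$:
\begin{gather}
|u^e|\le A\,\frac{\ell r}{t^2}\log\Big(2+\frac r\ell\Big),\qquad \lim_{t\to0}\big(\|u^e\|_H+\|u^e_t\|\big)=0,\label{eq:ue}\\
\|u^c\|_H+\|u^c_t\|+t\|e\|\le A\,t^{3\nu}.\label{eq:uc}
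\end{gather}
See \cite[Theorems 1.1 and 2.1]{KST} and \cite[Theorems 1.1 and 3.1, Section 5]{GK}. In the notation used there, $R=\lambda r$ and $t\lambda=t^{-\nu}$, and the first bound reads $|u^e|\lesssim(t\lambda)^{-2}R\log(2+R)$. The bound \eqref{eq:uc} is weaker than what is proved there, where the exponent $3$ is replaced by a large number.

\subsection{The Cauchy problem}
We work with the strong finite energy solutions of the standard local theory \cite{STZ,SS,CKM}, see also \cite[Section 2]{DKMM}. They are unique, they obey finite speed of propagation, and they can become singular only on the axis. We need three facts, in which $L^pL^q$ refers to $\R^{1+4}$.

\smallskip
\noindent(C1) If $k_{tt}-\Delta k+k/r^2=G$, then $k/r$ solves a radial wave equation on $\R^{1+4}$. The Strichartz estimates \cite{KT} bound $k/r$ in $L^2L^8\cap L^3L^6$ by the $\calH$ norm of the data plus $\|G\|_{L^1_tL^2(r\,dr)}$. The same holds in a backward cone.

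\smallskip
\noindent(C2) There is $\epsilon_*>0$ such that, if $\|(u,u_t)(t)\|_{\calH(\rho)}\le\epsilon_*$, then $u$ exists on $(t-\rho,t]$, and the $L^2L^8$ norm of $u/r$ over the backward cone with base $\{t\}\times(0,\rho)$ is $O(1)$.

\smallskip
\noindent(C3) Near a solution defined on a compact time interval, the flow between any two of its times is a local $C^1$ diffeomorphism for the $\calH$ topology. The solution depends continuously on the data, uniformly in time and in the norms of (C1). Smooth data give smooth solutions.

\smallskip
The $C^1$ dependence comes from the usual contraction argument. If $u$ and $u+z$ are solutions, the nonlinearity in the equation for $z/r$ has derivative $2r^{-2}\sin^2(u+z)$ with respect to $z/r$. It is therefore a $C^1$ map from $L^3L^6$ to $L^1L^2$. The inverse flow is obtained by reversing time.

\section{Separation of the perturbation into a change of scale and a remainder}\label{sec:sep}

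Let $u$ be a second solution of \eqref{eq:WM}. In the cone, set
\[
z=u-u_\nu,\qquad w=Q_\ell+z=u-v .
\]
We shall write
\begin{equation}\label{eq:decomp}
w=Q_\mu+g,\qquad \la g,Z_\mu\ra=0,\qquad d=\mu-\ell .
\end{equation}

\subsection{The orthogonality condition}

\begin{lemma}\label{lem:mod}
Suppose that $m/t$ and $\delta=\|w(t)-Q_m\|_H$ are small enough. Then there is a unique $\mu$ near $m$ for which \eqref{eq:decomp} holds, and $|\mu-m|/m+\|g\|_H\lesssim\delta$. It extends to a $C^1$ function of time near $t$.
\end{lemma}

\begin{proof}
Let $\Psi(t,\mu)=\la w-Q_\mu,Z_\mu\ra$, which is a $C^1$ function. By \eqref{eq:numbers} and \eqref{eq:scaling}, we have $|\Psi(t,m)|\lesssim m\delta$, and
\[
\partial_\mu\Psi=\la\phi_\mu,Z_\mu\ra+\la w-Q_\mu,\partial_\mu Z_\mu\ra\ge\tfrac12
\]
when $\mu/m$ is close to $1$. The intermediate value and implicit function theorems give the claim.
\end{proof}

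The next lemma is the gap between the first two eigenvalues of the associated Legendre equation of order one. The constant $\frac12$ matters, so we give a proof on the finite interval.

\begin{lemma}\label{lem:gap}
If $\mu\le t$, $\|g\|_H<\infty$ and $\la g,Z_\mu\ra=0$, then
\[
\|s_\mu g/r\|\le\tfrac12\|D_\mu g\|,\qquad \|g\|_H^2\le\tfrac32\|D_\mu g\|^2 .
\]
\end{lemma}

\begin{proof}
Use the variable $x=\log(r/\mu)\in(-\infty,x_1]$, where $x_1=\log(t/\mu)\ge0$. Then $s=s_\mu=1/\cosh x$, $\cos Q_\mu=-\tanh x$, and
\[
I:=\|s_\mu g/r\|^2=\int s^2g^2\,dx,\qquad \|D_\mu g\|^2=\int\big(g'+g\tanh x\big)^2dx=\int s^2\big((g/s)'\big)^2dx .
\]
Let $P(x)=\int_{-\infty}^xs^3g$. Then $P(x_1)=0$ by orthogonality, and $P=O(s^3)$ at $-\infty$. So there are no boundary terms in the next two integrations by parts. Since $(s^{-4}\tanh x)'=s^{-2}+4s^{-4}\tanh^2x$,
\[
0\le\int\big(P'+4P\tanh x\big)^2s^{-4}\,dx=I-4\int P^2s^{-2}\,dx .
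\]
Therefore
\[
I=\int P'\,\frac gs\,dx=-\int P\,(g/s)'\,dx\le\Big(\int P^2s^{-2}dx\Big)^{\frac12}\|D_\mu g\|\le\tfrac12I^{\frac12}\|D_\mu g\| .
\]
This is the first bound. The second follows from it and the identity
\[
\|D_\mu g\|^2=\|g\|_H^2-2I+g(x_1)^2\tanh x_1 .\qedhere
\]
\end{proof}

\subsection{The equations for the remainder}
Define
\[
h=w_t+\ell'\phi_\mu,\qquad q=w_r-\frac{\sin w}{r},\qquad n=\big(\|h\|^2+\|q\|^2\big)^{\frac12}.
\]
By \eqref{eq:ids},
\begin{equation}\label{eq:gt}
g_t=h+d'\phi_\mu,\qquad z_t=h-\ell'(\phi_\mu-\phi_\ell),\qquad u_t=h-\ell'\phi_\mu+v_t .
\end{equation}

\begin{proposition}\label{prop:system}
In the cone we have
\begin{equation}\label{eq:system}
\begin{split}
q_t&=h_r-\frac{\cos w}{r}\,h+\ell'\,\frac{\cos w-\cos Q_\mu}{r}\,\phi_\mu,\\
h_t&=q_r+\frac{1+\cos w}{r}\,q-\frac{\ell'd'}{\mu}\,Y_\mu+F_0+F_1+F_2,
\end{split}
\end{equation}
where
\begin{align*}
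F_0&=\ell''(\phi_\mu-\phi_\ell)-(\ell')^2\big(Y_\mu/\mu-Y_\ell/\ell\big),\\
F_1&=r^{-2}\sin u^e\,\big[\cos(2Q_\ell+u^e)-\cos(2w+u^e)\big],\\
F_2&=2r^{-2}\sin u^c\,\sin(u+u_\nu-u^c)\,\sin z .
\end{align*}
\end{proposition}

\begin{proof}
We have $q_t=(\partial_r-r^{-1}\cos w)(h-\ell'\phi_\mu)$, and $D_\mu\phi_\mu=0$. This gives the first equation. Next, subtract the equations for $u$ and $u_\nu$, and use $\Delta Q_\ell=f(Q_\ell)/r^2$. This yields
\[
w_{tt}=\Delta w-\frac{f(w)}{r^2}-\partial_t(\ell'\phi_\ell)+\frac{[f(Q_\ell+v)-f(Q_\ell)]-[f(w+v)-f(w)]}{r^2}.
\]
Add $u^e$ and $u^c$ one after the other, using $f(x+y)-f(x)=\sin y\cos(2x+y)$. The last fraction then becomes $F_1+F_2$. Finally,
\[
\Delta w-\frac{f(w)}{r^2}=q_r+\frac{1+\cos w}{r}\,q,\qquad
\partial_t\big[\ell'(\phi_\mu-\phi_\ell)\big]=F_0-\frac{\ell'd'}{\mu}Y_\mu .\qedhere
\]
\end{proof}

\subsection{The a priori assumptions}
Let $M\ge1$ and $0<\eta<\frac12$. We call $u$ \emph{controlled} on a time interval $J$ if it exists on $J$ and admits a decomposition \eqref{eq:decomp} with $\mu\in C^1(J)$ and
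\begin{equation}\label{eq:control}
(1-\eta)\ell\le\mu\le\eta t,\qquad \|g\|_H+\|h\|\le M\mu/t .
\end{equation}
From now on, $o(1)$ denotes a quantity which tends to zero as $\eta\to0$ with $M$ and $u_\nu$ fixed, uniformly over controlled solutions. We always take $\eta$ small in terms of $M$. Implicit constants depend on $u_\nu$, but \emph{not} on $M$ or $\eta$.

The first condition in \eqref{eq:control} forces $t^\nu\le2\eta$. Thus \eqref{eq:logs}, \eqref{eq:ue} and \eqref{eq:uc} give
\begin{equation}\label{eq:small}
\|g\|_H+\|h\|+\|v\|_H+\|v_t\|+\ell'\|\phi_\mu\|+t\|u^e/r\|_\infty=o(1).
\end{equation}
Since $q=g_r-r^{-1}(\sin(Q_\mu+g)-\sin Q_\mu)$, we have $\|q\|\le2\|g\|_H$ and $\|q-D_\mu g\|\le\frac12\|g\|_H^2$. By Lemma~\ref{lem:gap}, it follows that
\begin{equation}\label{eq:coercive}
\|s_\mu g/r\|\le\big(\tfrac12+o(1)\big)\|q\|,\qquad \|g\|_H\le2\|q\| .
\end{equation}

\section{Bounds for the evolution of the scale}\label{sec:scale}

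The derivative $d'$ is only of size $n$. We gain a small factor by passing to
\[
\zeta=d-\frac{\la g,\phi_\mu\ra}{\Lambda},\qquad \Lambda=\|\phi_\mu\|^2\ge\log\frac1\eta .
\]

\begin{proposition}\label{prop:scale}
If $u$ is controlled, then
\begin{gather}
d'=-\la h,Z_\mu\ra+o(1)\,n,\label{eq:dprime}\\
|\zeta-d|+t|\zeta'|\le o(1)\,tn .\label{eq:zeta}
\end{gather}
\end{proposition}

\begin{proof}
Differentiate the orthogonality condition, using \eqref{eq:gt}:
\[
0=\la h,Z_\mu\ra+d'\la\phi_\mu,Z_\mu\ra+(\ell'+d')\la g,\partial_\mu Z_\mu\ra+t\,g(t,t)Z_\mu(t).
\]
Here $|\la g,\partial_\mu Z_\mu\ra|\lesssim\|g\|_\infty\lesssim n$ and $tZ_\mu(t)\le6\eta^4$. Both $n$ and $\ell'$ are $o(1)$, so \eqref{eq:numbers} gives \eqref{eq:dprime}. In particular, $|\mu'|\lesssim\ell'+n\lesssim M\mu/t=o(1)$.

Next, we have $|\la g,Y_\mu\ra|\lesssim\mu\|g\|_\infty$, $t\phi_\mu(t)\le2$ and $0\le\la\phi_\mu,Y_\mu\ra\lesssim1$. Hence
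\begin{align*}
\frac{d}{dt}\la g,\phi_\mu\ra&=d'\Lambda+\la h,\phi_\mu\ra-\frac{\mu'}\mu\la g,Y_\mu\ra+t\,g(t,t)\phi_\mu(t)=d'\Lambda+O(\Lambda^{\frac12}n),\\
\Lambda'&=t\phi_\mu(t)^2-\frac{2\mu'}{\mu}\la\phi_\mu,Y_\mu\ra=O(M/t).
\end{align*}
Also $|\la g,\phi_\mu\ra|\le2t\|g\|_\infty\lesssim tn$. The terms containing $d'$ cancel in $\zeta'$, and we obtain
\[
|\zeta-d|\lesssim\Lambda^{-1}tn,\qquad |\zeta'|\lesssim\big(\Lambda^{-\frac12}+M\Lambda^{-2}\big)n .\qedhere
\]
\end{proof}

\section{Key energy estimate}\label{sec:energy}

\subsection{The source terms}

\begin{lemma}\label{lem:F01}
If $u$ is controlled, then
\[
\|F_0\|+\|F_1\|\lesssim\frac{|d|}{t^2}\sqrt{\frac\ell\mu}+o(1)\,\frac nt .
\]
\end{lemma}

\begin{proof}
Let $I$ be the interval with endpoints $\ell$ and $\mu$, so that $m\ge\ell/2$ for $m\in I$. We compare everything with
\begin{equation}\label{eq:model}
\int_I\frac{\ell}{t^2}\sqrt{\frac m\ell}\;\frac{dm}{m}=\frac{2\sqrt\ell}{t^2}\,\big|\sqrt\mu-\sqrt\ell\,\big|\le\frac{2|d|}{t^2}\sqrt{\frac\ell\mu}.
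\end{equation}
By \eqref{eq:scaling},
\[
\|F_0\|\lesssim\int_I\Big(\frac{\ell}{t^2m}+\frac{\ell^2}{t^2m^2}\Big)dm,
\]
which is dominated by \eqref{eq:model}.

In $F_1$, first replace $w$ by $Q_\mu$, and then move the scale from $\mu$ to $\ell$. Since
\[
|\partial_m\cos(2Q_m+u^e)|\le2(2s_m+|u^e|)\,s_m/m,
\]
this gives
\[
|F_1|\le\frac{2|u^e||g|}{r^2}+\int_I\frac{4|u^e|s_m^2+2|u^e|^2s_m}{r^2}\,\frac{dm}m .
\]
The first term has norm at most $2\|u^e/r\|_\infty\|g\|_H=o(1)n/t$. For the others we use \eqref{eq:ue}, the inequality $\log(2+r/\ell)\lesssim(m/\ell)^{\frac12}(1+r/m)^{\frac12}$, and $\|s_m\|\le t$:
\[
\Big\|\frac{u^es_m^2}{r^2}\Big\|\lesssim\frac\ell{t^2}\big\|\log(2+r/\ell)\,Y_m\big\|\lesssim\frac\ell{t^2}\sqrt{\frac m\ell},\qquad
\Big\|\frac{(u^e)^2s_m}{r^2}\Big\|\lesssim\frac{\ell^2}{t^3}\log^2\Big(2+\frac t\ell\Big)\lesssim\frac{\ell}{t^2}.
\]
So these terms are dominated by \eqref{eq:model} as well.
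\end{proof}

The term $F_2$ is negligible. It needs a separate argument only because we assume no regularity of $u^c$ beyond finite energy.

\begin{lemma}\label{lem:F2}
Let $u$ be controlled on $J$. There is an absolute constant $c>0$ such that $u$ exists on $[t-c\ell(t),t]$ for each $t\in J$. Moreover, there is a function $\omega\ge0$ on $J$ with
\[
\|F_2\|\le\omega\cdot\Big(n+\frac{|d|}t\Big),\qquad \int_{J\cap(0,t]}\omega\lesssim t^{\frac\nu2}\quad(t\in J).
\]
\end{lemma}

\begin{proof}
Let $t\in J$ and $\rho=c\ell(t)$. By \eqref{eq:gt} and \eqref{eq:small}, we have $\|(u,u_t)(t)\|_{\calH(2\rho)}\lesssim c+o(1)$. For small $c$, fact (C2) gives the first assertion. It also bounds $u/r$ in $L^2L^8$ over $[t-\rho,t]\times(0,\rho)$. In the part $r>\rho$ of the cone, $u$ is bounded at times in $J$, so this part contributes $O(\rho^{-1})$ to $|u|_8^2$. Thus $\int_{J\cap[t-\rho,t]}|u|_8^2\lesssim1$.

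The same argument applies to $u_\nu$. In addition, $u^a=Q_\ell+u^e$ satisfies $|u^a|\lesssim\min(1,r/\ell)$, so $|u^a|_8^2\lesssim\ell^{-1}$. Summing over $O(t/\ell)=O(t^{-\nu})$ intervals, and using $u^c=u_\nu-u^a$, we find
\begin{equation}\label{eq:crude}
\int_{J\cap[t/2,t]}|u|_8^2+\int_{t/2}^t\big(|u_\nu|_8^2+|u^c|_8^2\big)\lesssim t^{-\nu}.
\end{equation}

We now improve the bound on $u^c$. It solves $u^c_{tt}-\Delta u^c+u^c/r^2=G$, where
\[
|G|\le|e|+r^{-2}|f(u^a+u^c)-f(u^a)-u^c|\lesssim|e|+r^{-2}\big((u^a)^2+(u^c)^2\big)|u^c| .
\]
Hence $\|G\|\lesssim\|e\|+\ell^{-1}\|u^c\|_H+\|u^c\|_H|u^c|_8^2$. By \eqref{eq:uc} and \eqref{eq:crude}, we get $\int_{t/2}^t\|G\|\lesssim t^{2\nu}$. Then (C1) gives
\begin{equation}\label{eq:fine}
\int_{t/2}^t|u^c|_8^2\lesssim t^{4\nu}.
\end{equation}

By H\"older's inequality,
\[
\|F_2\|\le2|u^c|_8\big(|u|_8+|u_\nu|_8+|u^c|_8\big)|z|_4 .
\]
Since $z=Q_\mu-Q_\ell+g$, we have $|z|_4\le\|z\|_H\lesssim|d|/\ell+n\le t^{-\nu}(n+|d|/t)$. So we may take for $\omega$ a constant multiple of $t^{-\nu}|u^c|_8(|u|_8+|u_\nu|_8+|u^c|_8)$. By \eqref{eq:crude} and \eqref{eq:fine}, its integral over $J\cap[t/2,t]$ is $O(t^{-\nu+2\nu-\nu/2})=O(t^{\nu/2})$. A dyadic summation finishes the proof.
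\end{proof}

\subsection{The energy in the cone}

\begin{proposition}\label{prop:energy}
There is a constant $C_0$, depending only on $u_\nu$, such that a controlled solution satisfies
\begin{equation}\label{eq:energy}
-n'\le\frac{1+\nu+o(1)}{2t}\,n+C_0\,\frac{|d|}{t^2}\sqrt{\frac\ell\mu}+\omega\cdot\Big(n+\frac{|d|}t\Big)
\end{equation}
in the sense of distributions.
\end{proposition}

\begin{proof}
Pair the equations \eqref{eq:system} with $q$ and $h$. The terms $\pm r^{-1}hq\cos w$ cancel, and $qh_r+hq_r+hq/r=r^{-1}\partial_r(rhq)$. Together with the motion of the boundary, this produces the flux $\frac t2(h+q)^2|_{r=t}\ge0$. Hence, with $F=F_0+F_1+F_2$,
\begin{equation}\label{eq:identity}
\frac12(n^2)'\ge\ell'\Big\la q,\frac{\cos w-\cos Q_\mu}{r}\phi_\mu\Big\ra-\frac{\ell'}{\mu}\,d'\la h,Y_\mu\ra+\la h,F\ra .
\end{equation}
To justify this at finite energy, approximate $u$ and $u_\nu$ by smooth solutions on a compact time interval, keeping the function $\mu$ fixed. The derivation of \eqref{eq:system} did not use orthogonality. The sum $F_1+F_2$ equals $2r^{-2}\sin v\,\sin(w+Q_\ell+v)\sin z$, and by (C3) it converges in $L^1_tL^2(r\,dr)$. So the integrated form of \eqref{eq:identity} passes to the limit.

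For the first term on the right, use $|\cos w-\cos Q_\mu|\le s_\mu|g|+\frac12g^2$, $\phi_\mu\le1/\mu$ and \eqref{eq:coercive}. Its absolute value is at most
\[
\frac{\ell'}\mu\|q\|\Big(\|s_\mu g/r\|+\tfrac12\|g\|_H^2\Big)\le\frac{\ell'}{\mu}\big(\tfrac12+o(1)\big)\|q\|^2 .
\]
For the second term, use \eqref{eq:dprime}, the inequality $xy\ge-\frac14(x-y)^2$ and \eqref{eq:numbers}:
\[
-d'\la h,Y_\mu\ra=\la h,Z_\mu\ra\la h,Y_\mu\ra+o(1)n^2\ge-\tfrac7{120}\|h\|^2-o(1)n^2 .
\]
Finally, $\ell'/\mu\le(1+\nu)/((1-\eta)t)$. Thus
\[
\frac12(n^2)'\ge-\frac{1+\nu+o(1)}{2t}\,n^2-n\|F\| ,
\]
and Lemmas~\ref{lem:F01} and~\ref{lem:F2} give \eqref{eq:energy}.
\end{proof}

\section{Persistence of the change of scale and the proofs of the theorems}\label{sec:proof}

\subsection{Leaving the blow up regime}

\begin{proposition}\label{prop:exit}
Let $0<\nu<1$ and $B\ge1$. There is $\eta>0$ such that the following holds for every sufficiently small $t_*>0$. Let $u=u^{(a)}$, for small $a>0$, be solutions which at time $t_*$ satisfy
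\begin{equation}\label{eq:initial}
\big\|(z,z_t)+a(\phi_\ell,0)\big\|_{\calH(t_*)}\le Ba/t_* .
\end{equation}
Then for small $a$ there are times $t_1=t_1(a)\in(0,t_*)$ such that $u$ exists on $[t_1,t_*]$ and
\begin{equation}\label{eq:exit}
\lim_{a\to0}\big\|(u-Q_{\eta t_1},u_t)(t_1)\big\|_{\calH(t_1)}=0 .
\end{equation}
\end{proposition}

\begin{proof}
{\it (1) The initial time.} By \eqref{eq:scaling}, $\|Q_{\ell+a}-Q_\ell+a\phi_\ell\|_H\lesssim a^2/\ell^2$. So $\|w-Q_{\ell+a}\|_H\le2Ba/t_*$ at time $t_*$, once $a$ is small. Lemma~\ref{lem:mod} gives
\[
|d-a|\lesssim Bt_*^\nu a,\qquad \|g\|_H\lesssim Ba/t_* .
\]
By \eqref{eq:gt}, we also have $\|h\|\lesssim Ba/t_*+\ell'|d|/\ell$. For small $t_*$ we conclude that
\[
\tfrac12a\le d(t_*)\le2a,\qquad t_*n(t_*)\le K_0\,d(t_*),
\]
where $K_0$ depends only on $B$. Now put
\[
\gamma=\frac{1-\nu}4,\qquad K=2K_0+\frac{2C_0}{\gamma}+1,\qquad M=7K .
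\]
Choose $\eta$ small in terms of these constants, then $t_*$ with $t_*^\nu\le\eta/2$, and then $a$.

Let $J$ be the largest interval with right endpoint $t_*$ on which $u$ is controlled and
\begin{equation}\label{eq:boot}
tn<2Kd .
\end{equation}
All the required inequalities are strict at $t_*$, so $t_1=\inf J<t_*$. On $J$ we have $d>0$, that is, $\mu>\ell$.

\smallskip
{\it (2) The change of scale is almost constant.} By \eqref{eq:zeta} and \eqref{eq:boot},
\begin{equation}\label{eq:slow}
\tfrac12d\le\zeta\le\tfrac32d,\qquad t|\zeta'|\le o(1)\,\zeta\le\tfrac12\zeta .
\end{equation}
Hence, for $t\le t'$ in $J$,
\begin{equation}\label{eq:power}
\frac13\Big(\frac t{t'}\Big)^{\frac12}\le\frac{d(t)}{d(t')}\le3\Big(\frac{t'}t\Big)^{\frac12}.
\end{equation}
Since $d(t)\le\eta t$ on $J$, the lower bound with $t'=t_*$ shows that $t_1>0$.

\smallskip
{\it (3) Improving \eqref{eq:boot}.} Let $\theta=tn/\zeta$, so that $\theta\le4K$ on $J$. By \eqref{eq:energy} and \eqref{eq:slow},
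\[
-t\theta'=-\theta-\frac{t^2n'}{\zeta}+\theta\,\frac{t\zeta'}\zeta
\le\Big(-1+\frac{1+\nu}2+o(1)\Big)\theta+2C_0\sqrt{\ell/\mu}+6Kt\omega .
\]
The coefficient of $\theta$ is at most $-\gamma$. Integration gives
\begin{equation}\label{eq:theta}
\theta(t)\le2K_0\Big(\frac t{t_*}\Big)^\gamma+\int_t^{t_*}\Big(\frac t{t'}\Big)^\gamma\bigg(\frac{2C_0}{t'}\sqrt{\frac{\ell(t')}{\mu(t')}}+6K\omega(t')\bigg)dt' .
\end{equation}
We have $\ell\le\mu$ and $\int_J\omega=o(1)$, so $\theta\le K$. With \eqref{eq:coercive}, this yields
\[
tn\le\tfrac32Kd,\qquad \|g\|_H+\|h\|\le3n\le5K\mu/t\qquad\text{on }J.
\]

By Lemma~\ref{lem:F2} the solution continues below $t_1$. Since $\mu'$ is bounded, Lemma~\ref{lem:mod} continues the decomposition as well. By \eqref{eq:power}, $d(t_1)>0$. So every condition defining $J$ is strict at $t_1$, except possibly $\mu\le\eta t$. By maximality,
\[
\mu(t_1)=\eta t_1,\qquad\text{and hence}\qquad \tfrac12\eta t_1\le d(t_1)\le\eta t_1 .
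\]

\smallskip
{\it (4) The remainder at the exit time.} Let $a\to0$, with $\eta$ and $t_*$ fixed. By \eqref{eq:power}, $\frac12\eta t_1\le6a(t_*/t_1)^{\frac12}$, so $t_1\to0$. We claim that $\theta(t_1)\to0$, and we check this for each term of \eqref{eq:theta} at $t=t_1$.

The first term clearly tends to zero. For the second, write $t'=t_1y$. By \eqref{eq:power} again, $\mu(t')\ge d(t')\ge\frac16\eta t_1y^{-\frac12}$, so
\[
\frac{\ell(t')}{\mu(t')}\le\min\big(1,\;6\eta^{-1}t_1^\nu\,y^{\nu+\frac32}\big).
\]
The integral of the square root against $y^{-1-\gamma}dy$ tends to zero by dominated convergence. For the third term, split the integral at $t'=\sqrt{t_1}$ and use Lemma~\ref{lem:F2}. This gives the bound $O(K(t_1^{\nu/4}+t_1^{\gamma/2}))$, and the claim follows.

Therefore $n(t_1)\le\frac32\eta\,\theta(t_1)\to0$. At time $t_1$ we have $u-Q_{\eta t_1}=g+v$ and $u_t=h-\ell'\phi_\mu+v_t$. The norms $\|v\|_H$, $\|v_t\|$ and $\ell'\|\phi_\mu\|$ tend to zero because $t_1$ does. This proves \eqref{eq:exit}.
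\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
For $\ell\le t$ we have $\|(1-\chi(r/t))\phi_\ell\|_H\le B_0/t$, with an absolute constant $B_0$. Apply Proposition~\ref{prop:exit} with $B=B_0+1$, and fix an admissible $t_*\le t_0$.

If $t_0$ is itself admissible, take $t_*=t_0$. The data given by \eqref{eq:W} then satisfy \eqref{eq:initial}. In general, let $L$ be the derivative at $u_\nu$ of the flow from time $t_0$ to time $t_*$. By (C3), it is an isomorphism of $\calH$. Since $C_c^\infty(0,\infty)^2$ is dense in $\calH$, it contains a pair $W=(W_0,W_1)$ with
\[
\big\|LW+\big(\chi(r/t_*)\phi_{\ell(t_*)},0\big)\big\|_{\calH}\le\frac1{2t_*}.
\]
The perturbation $aW$ at time $t_0$ gives $(z,z_t)(t_*)=aLW+o(a)$ as $a\to0$. So \eqref{eq:initial} holds for small $a$ in this case too.

Now rescale space and time by $t_1$. By \eqref{eq:exit}, the rescaled data at time $1$ converge on $0<r<1$ to the data $(Q_\eta,0)$ of a static solution. Extend the difference to $r>1$, the first component by a multiple of $1/r$ and the second by zero. This at most doubles its norm. By (C3), for small $a$ the extended data give a solution $\hat u$ on $[0,1]$ with $(\hat u-Q_\eta,\hat u_t)\in C([0,1];\calH)$. In particular,
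\begin{equation}\label{eq:uniform}
\lim_{\rho\to0}\ \sup_{0\le t\le1}\|(\hat u,\hat u_t)(t)\|_{\calH(\rho)}=0 .
\end{equation}
By finite speed of propagation, $u(t,r)=\hat u(t/t_1,r/t_1)$ for $r\le t\le t_1$, as long as $u$ exists. So \eqref{eq:uniform} and (C2) exclude a singularity at any positive time, and \eqref{eq:uniform} gives \eqref{eq:noconc}. Finally, for small $t$ we can apply (C2) with $\rho$ slightly larger than $t$, which continues $u$ through time $0$. \qed

\begin{remark}\label{rem:sharp}
Given $\sigma>0$, take $\eta$ so small that $t|\zeta'|\le\frac\sigma2\zeta$ in \eqref{eq:slow}. Then $d(t)\gtrsim a(t/t_*)^{\sigma/2}$ on $J$. There is a time $t\in J$ with $d(t)=\ell(t)$, and it tends to zero with $a$. At that time $\|u-u_\nu\|_H\gtrsim1$, while $a\,t^{-1-\nu+\sigma}\to0$. So Theorem~\ref{thm:stable} fails with $-\sigma$ in place of $\sigma$.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:stable}}
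Take $M=1$, $\kappa=\min(1,\sigma/(2C_0))$ and $X=|\zeta|+\kappa tn$. Choose $\eta$ small in terms of $\kappa$, and fix $t_*\le t_0$ with $t_*^\nu\le\eta/2$. By enlarging $C$, we may assume that $\delta$ is small. Fact (C3) then proves the theorem on $[t_*,t_0]$. Together with Lemma~\ref{lem:mod}, it gives $X(t_*)\le C_1\delta$, with $C_1$ independent of $\delta$.

While $u$ is controlled, \eqref{eq:zeta} gives $|d|\le X$. Combining \eqref{eq:zeta} and \eqref{eq:energy},
\[
-tX'\le\Big(o(1)-\kappa\,\frac{1-\nu}2\Big)tn+2C_0\kappa|d|+\kappa t\omega\,(tn+|d|)\le(\sigma+2t\omega)X .
\]
Hence $X(t)\le2C_1\delta\,(t_*/t)^\sigma$. As long as this is at most $\kappa\eta\ell/10$, we have $|d|\le\eta\ell/10$ and $3n\le3\eta\ell/(10t)$, so all inequalities in \eqref{eq:control} are strict. By Lemmas~\ref{lem:mod} and~\ref{lem:F2}, the solution therefore exists and is controlled whenever $t^{1+\nu+\sigma}\ge C\delta$. At these times, \eqref{eq:scaling} and \eqref{eq:gt} give
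\[
\|z\|_H+\|z_t\|\lesssim\frac{|d|}\ell+n\lesssim\frac{X}{\kappa\ell},
\]
which is the required bound. \qed

\appendix
\section{Comparison with the argument of Krieger and Miao}\label{app}

This appendix is explanatory, and its last computation is formal. Numbers refer to the arXiv version of \cite{KM} from March 2018. The published version announces the same result, but we have not compared its proof.

We use the notation of \cite{KM}. Thus $R=\lambda r$, $d\tau=-\lambda\,dt$, primes denote $\tau$ derivatives, $\beta=\lambda'/\lambda$, $\phi_0=R/(1+R^2)$ and $\calD=\phi_0\,\partial_R\,\phi_0^{-1}$. The coefficient $c(\tau)$ of $\phi_0$ in the perturbation corresponds to our $-2d/\ell$. Up to lower order terms, it solves
\begin{equation}\label{eq:cODE}
c''+3\beta c'+(\beta'+2\beta^2)c+\mathsf h=0,\qquad \mathsf h=\lim_{R\to0}R^{-1}\calD^*\calD\veps,
\end{equation}
see \cite[(3.9)]{KM}. Without $\mathsf h$, the solutions are $\lambda^{-1}$ and $t\lambda^{-1}$, and both decay. The iteration in \cite{KM} needs the feedback of $c$ on $\mathsf h$ to be small. This is asserted in \cite[Lemma 10.8]{KM}.

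That lemma treats the source $\beta c'V\phi_0$, where $V=4R/(1+R^2)^2$. An integration by parts in time produces a boundary term. By \cite[(10.5)]{KM}, its main part is a nonzero multiple of $\beta c'\lim_{R\to0}k(R)/R$, where $k$ is a primitive, meaning that $\calD k=V\phi_0$.

The proof uses a truncation at $R\sim\tau$ of $k=\phi_0\int_0^RV$, for which the limit is zero. But this primitive behaves like $2\phi_0$ at infinity. When $\calD$ falls on the cutoff, it creates a term whose distorted Fourier transform has size $\log\tau$ at frequencies $\xi\lesssim\tau^{-2}$. This cancels the gain of $1/\log\tau$ on which the low frequency estimate relies. The primitive which needs no truncation is
\[
k=-\phi_0\int_R^\infty V=-\frac{2\phi_0}{1+R^2},\qquad\text{with}\qquad\lim_{R\to0}\frac{k(R)}R=-2 .
\]
So the boundary term is of the same size as the term $3\beta c'$ in \eqref{eq:cODE}.

To see the effect, let $\mathcal R$ be the commutator terms in \cite[(3.6)]{KM}, evaluated at $\veps=c\phi_0$:
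\[
\mathcal R=-V\phi_0\big[(2\beta^2+\beta')c+2\beta c'\big]-\beta^2c\,\big[2VR\,\partial_R\phi_0+\phi_0R\,\partial_RV\big].
\]
Neglect the time derivatives of $\calD\veps$, so that $\calD\calD^*\calD\veps=-\mathcal R$, and use the rapidly decaying primitive. We have $\int_0^\infty V=2$, $\int_0^\infty R\,\partial_RV=-2$ and $\int_0^\infty VR\,\partial_R\phi_0/\phi_0=0$. Therefore
\[
\mathsf h=\int_0^\infty\frac{\mathcal R}{\phi_0}\,dR=-4\beta c'-2(\beta'+\beta^2)c .
\]
Equation \eqref{eq:cODE} then becomes $(c'-\beta c)'=0$. Its solutions $\lambda$ and $t\lambda$ both grow. They correspond to $d=\mathrm{const}$ and $d=\mathrm{const}\cdot t$, and the first is the mode followed in Proposition~\ref{prop:exit}.

\end{document}
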